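\documentclass[10pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\phiC}{\phi^{\mathfrak C}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{Corner correctors and Ising universality:\\ the exponents $1/8$ and $1/4$ on every periodic planar graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the ferromagnetic Ising model on an arbitrary doubly periodic planar graph, with arbitrary periodic couplings. We prove that the spontaneous magnetization is asymptotic to a constant times $(\beta-\beta_c)^{1/8}$, with a power rate. We also prove that the critical two-point function is asymptotic to a constant times $|u-v|^{-1/4}$, for a suitable Euclidean norm. More generally, all full-plane spin correlations at and just below the critical temperature scale as on the square lattice. We regard a spin as the tip of a crack in a periodic medium. A \emph{corner corrector} in the sense of Josien, Raithel and Sch\"affner then replaces the explicit discrete spinors that are available on isoradial graphs.
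\end{abstract}

\section{Introduction}

This article brings an idea from homogenization in domains with corners to the universality problem for the planar Ising model. The free energy of a periodic planar ferromagnet can be computed by Fourier transform. Spin correlations are harder, because a spin creates a branch point for the underlying fermions. Near that point there is no translation invariance, and the solutions of the limiting equation are singular. The same two difficulties arise at a corner of a composite material.

\subsection{The problem under study}

Let $\GG$ be a connected, locally finite graph without loops, embedded in the plane with bounded faces and invariant under a lattice $\Lambda\simeq\Z^2$ of translations. Let $J_e>0$ be $\Lambda$-periodic couplings. We write $\av{\cdot}_\beta$ for the plus state of the Ising model with formal weight $\exp(\beta\sum_{uv}J_{uv}\sigma_u\sigma_v)$, and $\beta_c$ for the threshold above which $\av{\sigma_u}_\beta>0$.

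On the homogeneous square lattice, classical computations \cite{Yang,Wu} and their sequels \cite{CHI} give
\begin{equation}\label{laws}
\av{\sigma_u}_\beta\sim \mathrm{const}\,(\beta-\beta_c)^{1/8}\quad(\beta\downarrow\beta_c),
\qquad
\av{\sigma_u\sigma_v}_{\beta_c}\sim \mathrm{const}\,|u-v|^{-1/4}\quad(|u-v|\to\infty).
\end{equation}
The universality hypothesis predicts that \eqref{laws} holds for every $(\GG,J)$, after a linear change of coordinates, and that the scaling functions do not depend on $(\GG,J)$. We prove \eqref{laws}, and we prove the second prediction for $\beta\ge\beta_c$.

\subsection{Spin correlations beyond the square lattice}

On $\Z^2$, the near-critical scaling functions were found in \cite{WMTB}. They were related to Dirac operators with branch points by Sato, Miwa and Jimbo and by Palmer; see \cite{Palmer}. The critical $n$-point functions were obtained by Dub\'edat \cite{Dub1} and by Chelkak, Hongler and Izyurov \cite{CHI}.

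The closest result to ours is due to Chelkak, Izyurov and Mahfouf \cite{CIM}. They proved universality of critical and massive spin correlations on isoradial graphs with Baxter's Z-invariant weights \cite{Baxter}. Their proof uses Baxter's formula for the magnetization and discrete versions of $z^{\pm1/2}$ given by explicit integrals. Layered models have been treated by other exact methods \cite{AM,CHM}. A generic periodic model belongs to neither class.

For general periodic models, the critical point was identified by Li \cite{Li} and by Cimasoni and Duminil-Copin \cite{CDC}. Chelkak \cite{Che} proved crossing estimates and the convergence of critical FK interfaces to SLE$_{16/3}$. A scaling limit alone determines power laws only up to $o(1)$ in the exponent. As far as we know, neither statement in \eqref{laws} had been proved in this generality, even up to multiplicative constants.

\subsection{General discussion of the corner corrector}

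Josien, Raithel and Sch\"affner \cite{JRS} study $-\nabla\cdot a\nabla$ in a sector, the crack being the extreme case. Their idea is to give each singular solution of the homogenized equation its own corrector, which turns it into an exact solution of the heterogeneous equation. They proceed in three stages. Homogenization alone yields a weak estimate at the tip. This estimate is enough to repair the classical 2-scale expansion of the singular solution, which produces the corrector. The corrector then yields large-scale regularity, a Liouville principle, and an error estimate for an expansion that treats the singular and regular parts separately.

We follow this plan for the Kac--Ward operator. It homogenizes to a Dirac operator whose mass $m$ is proportional to $\beta-\beta_c$. For $m=0$, the relevant singular solutions at a spin are $\gamma z^{-1/2}$ with $\gamma\in\C$. Unlike in \cite{JRS}, the operator is not coercive, and only one real line of coefficients $\gamma$ admits a corrector. A conservation law leaves two candidate lines, and the Griffiths inequalities exclude one of them. The remaining line is the boundary condition of the homogenized operator at the tip.

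We obtain a resolvent estimate with a power rate, and from it
\[
\partial_m\log\av{\sigma_u}=\frac{c_*}{m}+O(m^{-1+c}),
\]
where $c_*$ does not depend on the graph. The rate makes the error integrable at $m=0$, which rules out slowly varying corrections. The square lattice shows that $c_*=1/8$.

Several other ingredients are borrowed. Differentiating a twisted determinant along a family of operators is the method of \cite{Palmer,Dub2}, and our formula for $c_*$ is an instance of the sum rule of \cite{DSC}. Norm-resolvent limits of Dirac operators with a shrinking flux were studied in the continuum in \cite{Tam}. We also use Kondrat'ev's weighted spaces \cite{Kon} and the smoothing technique of \cite{ZP}.

\subsection{Summary}

Section \ref{S2} lists the published results that we use and states our theorems. Section \ref{S3} gives the intermediate statements, which are proved in Sections \ref{S4}--\ref{S7}. Section \ref{S8} concludes.

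\section{Main results}\label{S2}

\subsection{Classical theory for the Kac--Ward operator}

Let $\Gamma$ be the dual graph of $\GG$, drawn periodically with polygonal edges. Subdividing an edge of $\Gamma$ amounts to splitting a coupling into parallel ones, so we may assume that the edges are straight. An edge $e$ of $\Gamma$ has weight $w_e=\exp(-2\beta J_e)$, and $\sigma_e$ denotes the product of the two spins that it separates.

For an oriented edge $e$, let $\bar e$ be its reversal. Choose periodically a unit complex number $\eta_e$ such that $\eta_e^{-2}$ is the direction of $e$. Define
\[
K(e,\bar e)=\frac{i\bar\eta_e\eta_{\bar e}}{w_e},\qquad
K(e,e')=-i\bar\eta_e\eta_{e'}\exp\big(\tfrac i2\alpha(\bar e,e')\big)\quad\text{if $e\ne e'$ have the same origin},
\]
where $\alpha\in(-\pi,\pi)$ is the turning angle. All other entries vanish. The matrix $K$ is real and antisymmetric. Up to a diagonal rescaling, it is the form of the Kac--Ward matrix used in \cite{CCK}.

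For a set $U=\{u_1,\dots,u_n\}$ of vertices of $\GG$, put $\sigma_U=\prod_j\sigma_{u_j}$. Join the $u_j$ in pairs, or to infinity, by paths of $\GG$, called cuts. The matrix $K_U$ is obtained by changing $w_e$ into $-w_e$ each time a cut crosses $e$.

Let $\Delta\supset U$ be a finite set of vertices with connected complement. We write $\av\cdot_\Delta$ for the measure with plus spins outside $\Delta$, and $K_U^\Delta$ for the restriction of $K_U$ to the edges bordering a vertex of $\Delta$.

Finally, group the oriented edges periodically into cells indexed by $x\in\Lambda$. Each cell has the same even number $d$ of oriented edges, and $K$ acts on functions $f:\Lambda\to\R^d$ by a finite sum
\[
Kf(x)=\sum_{y\in\Lambda}k_yf(x+y),\qquad k_{-y}=-k_y^{\top}.
\]
Its symbol is $\hat K(\xi)=\sum_yk_ye^{i\xi\cdot y}$. On the dual torus, $|\xi|$ denotes the distance to $0$.

\begin{theorem}[Known results]\label{known}\leavevmode
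\begin{enumerate}
\item[(i)] \textup{(\cite{KC}, \cite[Sections 1 and 3]{CCK}.)} For arbitrary weights in $(0,1)$, periodic or not, $K^\Delta$ is invertible and
\[
\av{\sigma_U}_\Delta^2=\det K_U^\Delta/\det K^\Delta .
\]
Moreover, $\av{\sigma_U}_\Delta\,(K_U^\Delta)^{-1}(e,e')$ is a linear combination of at most four order--disorder correlators
$\av{\sigma_U\sigma_v\sigma_{v'}\prod_{b\in P}w_b^{\sigma_b}}_\Delta$.
Here $v$ borders $e$, $v'$ borders $e'$, and $P$ is a set of edges. The coefficients are bounded in terms of a lower bound on the weights.

\item[(ii)] \textup{(\cite[Theorem 1.1 and Sections 3--4]{CDC}, with \cite{KOS,MR}.)} For periodic weights, $\det\hat K(0)=p(w)^2\prod_{e\in\Gamma/\Lambda}w_e^{-2}$. Here $p(w)=\sum_P\pm\prod_{e\in P}w_e$, the sum is over the even subgraphs of $\Gamma/\Lambda$, and the sign is $+$ exactly when $P$ is null-homologous modulo $2$. One has $p(w)=0$ if and only if $\beta=\beta_c$. In that case $\det\hat K(\xi)\asymp|\xi|^2$ on the dual torus.

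\item[(iii)] \textup{(\cite{Yang,BGJS} and \cite{Dub1,CHI}.)} On $\Z^2$ with $J=1$, one has $\av{\sigma_0}_\beta=(1-\sinh^{-4}2\beta)^{1/8}$ for $\beta>\beta_c$. Let $n$ be even and let $u_j$ be at bounded distance from $z_j/\delta$. As $\delta\to0$, locally uniformly in distinct $z_1,\dots,z_n\in\C$,
\[
\delta^{-n/8}\av{\sigma_U}_{\beta_c}\to C_\square^n\,\mathcal S(z),\qquad
\mathcal S(z):=\Big(2^{-n/2}\sum_{s\in\{\pm1\}^n,\ \sum s_j=0}\ \prod_{j<l}|z_j-z_l|^{s_js_l/2}\Big)^{1/2},
\]
with a constant $C_\square>0$.
\end{enumerate}
\end{theorem}

We have stated (ii) on the dual graph, using the Kramers--Wannier duality of Kac--Ward determinants from \cite{CDC}. The last assertion of (ii) reflects that the spectral curve is a Harnack curve, whose only singularities are ordinary isolated real nodes.

The factor $\prod_{b\in P}w_b^{\sigma_b}$ reverses the signs of the couplings on $P$. Comparing high-temperature expansions term by term, we deduce from (i) that
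\begin{equation}\label{apriori}
|(K_U^\Delta)^{-1}(e,e')|\le C\max_{v,v'}\frac{\av{\sigma_U\sigma_v\sigma_{v'}}_\Delta}{\av{\sigma_U}_\Delta},
\end{equation}
where $v$ borders $e$ and $v'$ borders $e'$. We also use the Griffiths inequalities: $\av{\sigma_A\sigma_B}\ge\av{\sigma_A}\av{\sigma_B}\ge0$, and correlations increase with the couplings.

\subsection{Statement of the main results}

Lemma \ref{normal} below provides a constant $\mu>0$ and a linear identification of the plane with $\C$, under which $\Lambda$ has covolume $1$. They are such that, near $\xi=0$ and $\beta=\beta_c$,
\[
\det\hat K(\xi)=\mathrm{const}\,(|\xi|^2+m^2)+O(|\xi|^3+|m|^3),\qquad m:=\mu(\beta-\beta_c).
\]
All positions and distances refer to these coordinates. On $\Z^2$ the distance is the usual one, by symmetry.

\begin{theorem}[Magnetization]\label{Tmag}
There are $\Lambda$-periodic constants $A_u>0$ such that, as $\beta\downarrow\beta_c$,
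\[
\av{\sigma_u}_\beta=A_u\,m^{1/8}\big(1+O(m^{c})\big),\qquad c=\tfrac1{240}.
\]
\end{theorem}

Given distinct points $z_1,\dots,z_n\in\C$, a number $\bar m\ge0$ and a small $\delta>0$, choose vertices $u_j$ at bounded distance from $z_j/\delta$. Set
\[
S^\delta_{\GG}(\bar m;z):=\frac{\av{\sigma_{u_1}\cdots\sigma_{u_n}}_{\beta_c+\delta\bar m/\mu}}{\delta^{n/8}A_{u_1}\cdots A_{u_n}}.
\]
Let $S^\delta_{\Z^2}$ be the same quantity for the homogeneous square lattice.

\begin{theorem}[Universality of correlations]\label{Tcor}
Let $\bar m\ge0$, and assume that $n$ is even if $\bar m=0$. Then, locally uniformly in distinct $z_1,\dots,z_n$,
\[
S^\delta_{\GG}(\bar m;z)\big/S^\delta_{\Z^2}(\bar m;z)\longrightarrow1\qquad\text{as }\delta\to0.
\]
\end{theorem}

\begin{corollary}[Critical correlations]\label{Ccrit}
There is a constant $\mathcal C>0$, independent of $(\GG,J)$, such that $S^\delta_\GG(0;z)\to\mathcal C^n\mathcal S(z)$ for every even $n$. In particular,
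\[
\av{\sigma_u\sigma_v}_{\beta_c}\sim\mathcal C^2A_uA_v\,|u-v|^{-1/4}\qquad\text{as }|u-v|\to\infty .
\]
\end{corollary}

\subsection{Discussion of the results}

No symmetry or integrability is assumed for $(\GG,J)$. The same amplitudes $A_u$ occur in both laws \eqref{laws}, so the ratio of their prefactors is universal. For $n=2$ and $\bar m>0$, Theorem \ref{Tcor} carries the low-temperature Painlev\'e~III scaling function of \cite{WMTB} over to every periodic graph.

The value $1/8$ and the formula for $\mathcal S$ are imported from the square lattice. The rate $c$ is not meant to be optimal. We make no claim about $\beta<\beta_c$ or about bounded domains.

\section{Strategy of proof}\label{S3}

We write $\partial=\frac12(\partial_1-i\partial_2)$ and $\dbar=\frac12(\partial_1+i\partial_2)$. All Hilbert spaces are real, and $\C$ carries the scalar product $\re(F\bar H)$. We denote by $(\cdot,\cdot)$ the $L^2$ product, by $\|\cdot\|_\Omega$ the norm of $L^2(\Omega)$, and by $B_\rho(z)$ a disc. The symbol $\lesssim$ hides constants that depend only on $(\GG,J)$, on $n$, on the bound for $|z_j-u_j|$ below, and on the parameter $\kappa$ when it is present. Throughout, $0\le m\le m_0$ with $m_0$ small.

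\subsection{The homogenized operator}

\begin{lemma}\label{normal}
One can choose $\mu>0$, coordinates in which $\Lambda$ has covolume $1$, and $M\in GL_d(\R)$ with the following property. Replace $k_y$ by $M^\top k_yM$, and write $f=(f^\parallel,f^\perp)\in\C\oplus\R^{d-2}=\R^d$. Then at $m=0$, for smooth $\C$-valued $F$,
\begin{equation}\label{nf}
\sum_yk_y=0\oplus k^\perp,\qquad
\Big(\sum_yk_y\,(y\cdot\nabla) F\Big)^\parallel=-2i\,\partial\bar F,\qquad
\Big(\sum_y\partial_mk_y\,F\Big)^\parallel=iF,
\end{equation}
where $k^\perp$ is invertible.
\end{lemma}

We make this replacement from now on. We write $K_{U,m}$ and $K_m=K_{\emptyset,m}$ to display the mass. The homogenized operator is
\[
D_mF:=i\,(mF-2\partial\bar F).
\]

Fix points $z_j\in\C$ at bounded distance from the $u_j$, and call them \emph{tips}. Put
\[
r(z)=\min_j|z-z_j|,\qquad \tau_j(z)=(z-z_j)^{-1/2}.
\]
A \emph{spinor} is a function on the double cover of $\C$ branched at the tips that changes sign between the sheets. The signs along the cuts say that $K_U$ is $K$ acting on odd functions on the corresponding double cover of $\Gamma$.

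A cell at distance at least $C$ from the tips lifts to two disjoint copies. We may therefore regard $K_{U,m}$ as an operator on $\R^d$-valued lattice spinors, given by $\sum_yk_yf(x+y)$ wherever $r(x)\ge C$. For the remaining cells we fix any identification. There $K_{U,m}$ is just a bounded antisymmetric matrix of finite range, smooth in $m$. We extend lattice spinors to be constant on the translates of a fundamental parallelogram $Q$. This embeds $\ell^2$ isometrically in $L^2$.

\begin{lemma}\label{cont}
Let $F$ be a $\C$-valued spinor with $F,\dbar F\in L^2$, the derivative being taken away from the tips. Then there are unique $\gamma_j\in\C$ such that $F-\gamma_j\tau_j$ is of class $H^1$ near $z_j$. Let $D_{U,m}$ be the restriction of $D_m$ to those $F$ for which all $\gamma_j$ are real.

For $m>0$, the operator $D_{U,m}$ is skew-adjoint and $\|D_{U,m}^{-1}\|\le1/m$. If the tips are at mutual distance at least $\kappa/m$, then $H=D_{U,m}^{-1}h$ satisfies
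\begin{equation}\label{contreg}
\|H\|_{\{r<\rho\}}+\rho\|\nabla H\|_{\{r>\rho\}}\lesssim m^{-1}(m\rho)^{1/2}\|h\|\qquad\text{for }0<\rho\le1/m .
\end{equation}
\end{lemma}

The operator $D_{U,m}$ depends only on $m$ and on the tips.

\subsection{The corner corrector and regularity at a tip}

\begin{proposition}[Corner corrector and Liouville principle]\label{corr}
Let $U=\{u\}$, with the tip at $0$. The solutions of $K_{u,0}f=0$ with $f/(1+r)\in L^2$ form a line. It is spanned by a spinor
\[
Z=z^{-1/2}+\phiC\qquad\text{with }\phiC\in L^2 .
\]
Moreover, every lattice spinor with $f/(1+r)\in L^2$ satisfies
\begin{equation}\label{hardy}
\min_{\gamma\in\R}\Big\|\frac{f-\gamma Z}{1+r}\Big\|\lesssim\|K_{u,0}f\| .
\end{equation}
\end{proposition}

We write $Z_j=\tau_j+\phiC_j$ for this solution at the tip $z_j$. By periodicity, $\|\phiC_j\|\lesssim1$.

\begin{corollary}[Large-scale regularity]\label{reg}
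Let $L\ge C$ and $mL\le1$, and assume that $B_{4L}(z_j)$ contains no other tip. For a lattice spinor $f$, put $N=\|f\|_{B_{3L}(z_j)}+L\|K_{U,m}f\|_{B_{3L}(z_j)}$. There is $\gamma_j\in\R$ such that, for $1\le\rho\le L$,
\[
|\gamma_j|\lesssim L^{-1/2}N,\qquad
\|f-\gamma_jZ_j\|_{B_\rho(z_j)}\lesssim\frac\rho L\,N,\qquad
\|f\|_{B_\rho(z_j)}\lesssim\Big(\frac\rho L\Big)^{1/2}N .
\]
\end{corollary}

\subsection{Error estimate and variation of the correlations}

\begin{proposition}\label{res}
Let $\kappa\in(0,1]$, and let $m>0$ be small in terms of $\kappa$ and $n$. Assume that the tips are at mutual distance at least $\kappa/m$; the case $U=\emptyset$ is allowed. Then $K_{U,m}$ is invertible on $\ell^2$, $\|K_{U,m}^{-1}\|\lesssim1/m$, and
\[
\|K_{U,m}^{-1}g-D_{U,m}^{-1}g^\parallel\|\lesssim m^{-7/8}\|g\|\qquad\text{for all }g\in\ell^2 .
\]
\end{proposition}

\begin{proposition}\label{var}
There is a function $\Phi(m;z_1,\dots,z_n)$, independent of $(\GG,J)$, such that under the assumptions of Proposition \ref{res}
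\[
\partial_m\log\av{\sigma_U}=\Phi(m;z_1,\dots,z_n)+O(m^{-1+c}).
\]
For $n=1$, one has $\Phi=c_*/m$ with a constant $c_*$.
\end{proposition}

One more estimate is needed to reach the critical point itself.

\begin{lemma}\label{small}
Let $n$ be even and $\kappa\in(0,1]$. Assume that the tips lie in $B_{R/2}(0)$, at mutual distance at least $\kappa R$. If $R$ is large and $mR>0$ is small in terms of $\kappa$ and $n$, then
\[
|\partial_m\log\av{\sigma_U}|\lesssim R\log\frac1{mR}.
\]
\end{lemma}

\section{The homogenized problem: Arguments for Lemmas \ref{normal} and \ref{cont}}\label{S4}

\subsection{Normal form: Proof of Lemma \ref{normal}}

\paragraph{Step 1: The zero of $p$ at $\beta_c$ is simple.}
Since $p(0)=1$, Theorem \ref{known}(ii) shows that $p\ge0$ whenever $\beta\ge\beta_c$, for any periodic couplings. By the Griffiths inequalities, this condition is preserved when a weight is decreased. Hence $\partial p/\partial w_e\le0$ for all $e$, at every zero of $p$ in the open unit cube. If $dp/d\beta$ vanished at $\beta_c$, we would therefore have a point of the open cube where $p=0$ and $\nabla p=0$.

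Consider a coordinate segment through such a point. The polynomial $p$ is affine in each variable, so it vanishes on the segment. Each partial derivative is then affine and nonpositive on the segment, and zero at an interior point. So $\nabla p$ vanishes on the segment too. Changing one coordinate at a time gives $p\equiv0$, which is absurd.

\paragraph{Step 2: Reduction to a $2\times2$ block.}
At $\beta_c$, the matrix $\sum_yk_y$ is real, antisymmetric, singular and of even size. Its kernel therefore has even dimension $q\ge2$. This forces $\det\hat K(\xi)=O(|\xi|^q)$, so $q=2$. Choose an orthonormal basis in which the matrix is $0\oplus k^\perp$, and note that $\det k^\perp>0$.

Put $t=\beta-\beta_c$. The off-diagonal blocks of $\hat K(\xi)$ are $O(|\xi|+|t|)$. The first diagonal block is
\[
iA(\xi)+\mu t\,\mathsf J+O(|\xi|^2+t^2),
\]
where $A(\xi)$ is real symmetric and linear in $\xi$, $\mathsf J$ is the rotation by $\pi/2$, and $\mu\in\R$. Consequently
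\[
\det\hat K(\xi)=\det k^\perp\,\big(-\det A(\xi)+\mu^2t^2\big)+O(|\xi|^3+|t|^3).
\]
Step 1 gives $\mu\neq0$, and Theorem \ref{known}(ii) gives $\det A(\xi)<0$ for $\xi\ne0$.

The plane formed by the matrices $A(\xi)$ thus contains no nonzero semidefinite matrix. By separation, there is a positive definite $X$ with $\tr(XA(\xi))=0$ for all $\xi$. After congruence by $X^{1/2}$, all the $A(\xi)$ are traceless. A further reflection, if needed, makes $\mu>0$.

On $\R^2=\C$ we now have $\mathsf JF=iF$ and $A(\xi)F=a(\xi)\bar F$, where $a$ is a real-linear isomorphism onto $\C$. Choose coordinates in the plane so that $a(\xi)=-i(\xi_1-i\xi_2)$. Multiplying $X$ by a positive constant adjusts the covolume to $1$. \qed

\subsection{The Dirac operator with tips: Proof of Lemma \ref{cont}}

\paragraph{Step 1: One tip.}
For $z=e^{t+i\theta}$ we have $2\bar z\dbar=\partial_t+i\partial_\theta$, and spinors have angular frequencies $l\in\frac12+\Z$. Let $s\in\{0,1\}$. After conjugation by $e^{st}$, the symbol of this operator is $i\zeta-s-l$, where $\zeta$ is dual to $t$. Its modulus is comparable to $1+|\zeta|+|l|$. Hence, if $r^sh\in L^2$, the equation $\dbar F_1=h$ has a unique solution with $r^{s-1}F_1\in L^2$, and
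\begin{equation}\label{kon}
\|r^{s-1}F_1\|+\|r^s\nabla F_1\|\lesssim\|r^sh\| .
\end{equation}
By Laurent expansion, we also have:
\begin{equation}\label{laurent}
\text{if $\dbar F=0$ on $\C\setminus\{0\}$ and $F/(1+r)\in L^2$, then $F=\gamma z^{-1/2}$ for some $\gamma\in\C$.}
\end{equation}

\paragraph{Step 2: Conclusion.}
Let $\chi$ be a cut-off around $z_j$ whose support avoids the other tips. Apply \eqref{kon} with $s=0$ to $h=\dbar(\chi F)$, and then \eqref{laurent}. This gives $\chi F=F_1+\gamma_j\tau_j$, which is the first assertion.

The regular parts can be approximated in $H^1$ by spinors vanishing near the tips. So, for $F$ and $F'$ with coefficients $\gamma_j$ and $\gamma_j'$, Stokes' formula gives $\int\dbar(FF')=-\pi\sum_j\gamma_j\gamma_j'$. It follows that
\begin{align*}
(D_mF,F')+(F,D_mF')&=2\pi\sum_j\im(\gamma_j\gamma_j'),\\
\|D_mF\|^2&=4\|\dbar F\|^2+m^2\|F\|^2+2\pi m\sum_j\re(\gamma_j^2).
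\end{align*}
An element $F'$ of the domain of the adjoint has $\dbar F'\in L^2$, and the first identity forces its coefficients to be real. Hence $D_{U,m}$ is skew-adjoint. The second identity gives $\|D_{U,m}^{-1}\|\le1/m$, and $\|\dbar H\|\le\|h\|$ for $H=D_{U,m}^{-1}h$.

For \eqref{contreg}, decompose $\chi H$ as above, with $\chi$ at scale $\kappa/m$. Then $\|F_1/|z-z_j|\|+\|\nabla F_1\|\lesssim\|h\|$. Comparing norms on an annulus at that scale gives $|\gamma_j|\lesssim m^{-1/2}\|h\|$. These bounds prove \eqref{contreg} near the tips. Elsewhere, use a cut-off and the identity $\|\nabla F\|=2\|\dbar F\|$, valid for $H^1$ spinors vanishing near the tips. \qed

\subsection{Estimates in the bulk}

On lattice functions, $\nabla$ denotes the differences along a basis of $\Lambda$. The symbol of $D_m$ multiplies norms by $(|\xi|^2+m^2)^{1/2}$. For small $\epsilon=|\xi|+m$, the two block rows of $\hat K_m(\xi)$ therefore give
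\[
|v^\perp|\lesssim|\hat K_mv|+\epsilon|v|,\qquad
\epsilon|v^\parallel|\lesssim|\hat K_mv|+\epsilon|v^\perp|+\epsilon^2|v|.
\]
For other $\xi$ the symbol is invertible. Hence, on the whole torus,
\begin{equation}\label{symb}
|v^\perp|+(|\xi|+m)|v|\lesssim|\hat K_m(\xi)v| .
\end{equation}
We record three consequences of \eqref{symb}, and then a consistency estimate.

\paragraph{Green function.}
For $m>0$, derivatives of order $q$ of $\hat K_m^{-1}$ are $O((|\xi|+m)^{-1-q})$. A dyadic decomposition in $\xi$ gives
\begin{equation}\label{green}
|K_m^{-1}(x,y)|\lesssim(1+|x-y|)^{-1}(1+m|x-y|)^{-1}.
\end{equation}
In the same way, the kernel of $D_{\emptyset,m}^{-1}$ is $O(|x-y|^{-1}(1+m|x-y|)^{-1})$.

\paragraph{Caccioppoli estimate.}
On a disc that stays at distance $C$ from the tips, spinors are ordinary functions. If $B_{2\rho}$ is such a disc and $\rho\ge C$, we apply \eqref{symb} to $f$ times a cut-off and obtain
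\begin{equation}\label{cacc}
\|(\nabla f,f^\perp)\|_{B_\rho}\lesssim\|K_{U,m}f\|_{B_{2\rho}}+\rho^{-1}\|f\|_{B_{2\rho}} .
\end{equation}
A Whitney covering turns this into
\begin{equation}\label{cacc2}
\|(\nabla f,f^\perp)\|_{\{r>2\rho\}}\lesssim\|K_{U,m}f\|+\|f/r\|_{\{r>\rho\}} .
\end{equation}

\paragraph{Interior regularity.}
If $K_mf=0$ in $B_\rho$, then \eqref{cacc} applies to all differences of $f$. Sobolev embedding gives
\begin{equation}\label{interior}
|f|+\rho|\nabla f|+\rho|f^\perp|\lesssim\rho^{-1}\|f\|_{B_\rho}\qquad\text{in }B_{\rho/2}.
\end{equation}
Solutions of $D_mF=0$ satisfy the same bound.

\paragraph{Smoothing.}
Let $\ell\ge1$ and $m\ell\le1$. Put $f_\ell=\varphi_\ell*1_Q*f$, where $\varphi_\ell$ is a standard mollifier at scale $\ell$. Up to a translation, $1_Q*f$ is the bilinear interpolant of $f$. The spinor $f_\ell$ is defined where $r\ge C\ell$, and smoothing commutes there with $K_{U,m}$.

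In the following inequalities, the left-hand side is taken over any set on which $r\ge2C\ell$, and the right-hand side over its $C\ell$-neighbourhood:
\begin{gather}
\ell^{-1}\|f_\ell-f\|+\|\nabla f_\ell\|+\ell\|\nabla^2f_\ell\|\lesssim\|\nabla f\|,\label{moll}\\
\|D_mf_\ell^\parallel-(K_{U,m}f)_\ell^\parallel\|\lesssim\ell^{-1}\|(\nabla f,f^\perp)\|+m^2\|f\| .\label{cons}
\end{gather}
Estimate \eqref{moll} is standard. For \eqref{cons}, Taylor's formula and \eqref{nf} bound the left-hand side by the norms of $\nabla^2f_\ell$, $\nabla f_\ell^\perp$, $m\nabla f_\ell$, $mf_\ell^\perp$ and $m^2f_\ell$. For $m=0$ and $\ell=1$, the same computation allows us to replace the right-hand side of \eqref{cons} by $\|(\nabla^2f,\nabla f^\perp)\|$.

\section{The corner corrector: Arguments for Proposition \ref{corr} and Corollary \ref{reg}}\label{S5}

\begin{proof}[Proof of Proposition \ref{corr}]
Let $\mathcal Z$ be the space of solutions in the statement, and put $\tau=z^{-1/2}$. When a lattice operator acts on $\tau$, we sample $\tau$ on $\Lambda$ and set it to zero near the tip. This changes $\tau$ by an element of $L^2$. Step 1 proves a weak estimate that involves no corrector. Steps 2--4 show that $\dim\mathcal Z\le1$, and Step 5 constructs the corrector.

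\paragraph{Step 1: A weak estimate.}
Let $f/(1+r)$ and $K_{u,0}f$ belong to $L^2$. Suppose first that $f$ vanishes on $B_{R_0}(0)$, where $R_0\gg\ell$. Put $N=\|K_{u,0}f\|+\|f/r\|$. By \eqref{cacc2}, $\|(\nabla f,f^\perp)\|\lesssim N$. Using \eqref{moll}, then \eqref{kon} with $s=0$, and finally \eqref{cons}, we find
\[
\|f/r\|\lesssim\|f_\ell^\parallel/r\|+\frac\ell{R_0}N
\lesssim\|K_{u,0}f\|+\Big(\frac1\ell+\frac\ell{R_0}\Big)N .
\]
Fix $\ell$ and then $R_0$ so large that the term $\|f/r\|$ on the right can be absorbed. For general $f$, a cut-off now gives
\begin{equation}\label{weak}
\|f/(1+r)\|\lesssim\|K_{u,0}f\|+\|f\|_{B_{3R_0}(0)} .
\end{equation}
It follows that
\begin{equation}\label{hardy2}
\min_{Y\in\mathcal Z}\|(f-Y)/(1+r)\|\lesssim\|K_{u,0}f\| .
\end{equation}
Otherwise, there are $f_k$ of norm $1$ and orthogonal to $\mathcal Z$ in the weighted space, with $\|K_{u,0}f_k\|\to0$. A subsequence converges on the finitely many cells that meet $B_{3R_0}(0)$. By \eqref{weak} it converges in the weighted space. Its limit lies in $\mathcal Z$, a contradiction.

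\paragraph{Step 2: Every $Y\in\mathcal Z$ equals $\gamma\tau+\psi$, with $\gamma\in\C$ and $\psi\in L^2$.}
Apply \eqref{cacc} to $Y$ and to its differences, on a Whitney covering. We find that $(\nabla Y,Y^\perp)$ and $r(\nabla^2Y,\nabla Y^\perp)$ are square integrable outside a disc.

Let $F$ be $Y_\ell^\parallel$ for $\ell=1$, cut off near the tip. Then $Y-F\in L^2$ by \eqref{moll}, and $r\,\dbar F\in L^2$ by the remark after \eqref{cons}. Estimate \eqref{kon} with $s=1$ provides $F_1\in L^2$ with $\dbar F_1=\dbar F$. By \eqref{laurent}, $F-F_1=\gamma\tau$. The coefficient $\gamma$ is unique because $\tau\notin L^2$.

\paragraph{Step 3: The coefficient $\gamma$ is real or purely imaginary.}
Let $\chi_\rho=\chi(\cdot/\rho)$, where $\chi$ is a fixed cut-off equal to $1$ near $0$. Antisymmetry gives $(Y,[K_{u,0},\chi_\rho]Y)=0$. The commutator has norm $O(1/\rho)$. It is supported in an annulus on which $\tau$ has norm $O(\rho^{1/2})$. Replacing $Y$ by $\gamma\tau$ therefore produces an error $O(\rho^{-1/2})$. By \eqref{nf}, as $\rho\to\infty$,
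\[
0=\re\int2i\,\dbar\chi_\rho\,\frac{\gamma^2}{z}+o(1)=2\pi\im(\gamma^2)+o(1).
\]

\paragraph{Step 4: If $\gamma\in i\R$, then $Y=0$.}
Let $m>0$. For all vertices $v,v'$, the Griffiths inequalities give
\[
\av{\sigma_u\sigma_v\sigma_{v'}}\av{\sigma_u\sigma_v}\le\av{\sigma_{v'}}\lesssim\av{\sigma_u}.
\]
For the last inequality, translate $v'$ to a vertex $v''$ near $u$ and use $\av{\sigma_u}\ge\av{\sigma_{v''}}\av{\sigma_u\sigma_{v''}}$. Recall also that a two-point function is at least the product of $\tanh(\beta_cJ_e)$ along any path joining its two vertices.

Let $\Delta\uparrow\GG$ along a subsequence in \eqref{apriori}. For each oriented edge $e$, we obtain a solution of $K_{u,m}g_e=\delta_e$ with $\sup|g_e|\le C(e)$, uniformly in $m$. Testing against these solutions shows that every summable lattice spinor $q$ satisfies
\begin{equation}\label{l1}
|q(x)|\le C(x)\,\|K_{u,m}q\|_{\ell^1},\qquad\text{uniformly in }0<m\le m_0 .
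\end{equation}

Put $\omega=e^{-m|z|}$. Since $\bar\gamma=-\gamma$, a direct computation gives $D_m(\gamma\omega\tau)=0$. We use this to deform $Y$ into an approximate solution at mass $m$. We have
\[
K_{u,m}(\omega Y)=TY,\qquad T:=K_{u,m}\,\omega-\omega\,K_{u,0}.
\]
The operator $T$ has finite range and coefficients $O(m\omega)$. The functions $m\omega$ are bounded in $\ell^2$ and tend weakly to zero as $m\to0$. Hence $\|T\psi\|_{\ell^1}\to0$.

Next put $\epsilon_m=m\omega\,(1+r)^{-1/2}\big(m+(1+r)^{-1}\big)$, so that $\|\epsilon_m\|_{\ell^1}\lesssim m^{1/2}$. Away from the tip, Taylor's formula and \eqref{nf} give
\[
(T(\gamma\tau))^\parallel=D_m(\gamma\omega\tau)-\omega D_0(\gamma\tau)+O(\epsilon_m)=O(\epsilon_m).
\]
The other component is removed by the usual corrector $h=\big(0,-(k^\perp)^{-1}(T(\gamma\tau))^\perp\big)$. Indeed $|\nabla h|+m|h|\lesssim\epsilon_m$, and so $K_{u,m}h=-(0,(T(\gamma\tau))^\perp)+O(\epsilon_m)$. In the finitely many cells near the tip, all these terms are $O(m)$.

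Thus $q=\omega Y+h$ is summable and $\|K_{u,m}q\|_{\ell^1}\to0$. Since $q\to Y$ pointwise, \eqref{l1} gives $Y=0$.

\paragraph{Step 5: Construction of the corrector.}
By Steps 2--4, the linear map $Y\mapsto\gamma$ is injective on $\mathcal Z$ and takes real values. In view of \eqref{hardy2}, it remains to prove that $\mathcal Z\ne\{0\}$.

Suppose the contrary. As in \cite{JRS}, we start from the classical 2-scale expansion of the singular function, cut off at the tip:
\[
\tilde\tau=\tau-\big(0,(k^\perp)^{-1}(K_{u,0}\tau)^\perp\big).
\]
By \eqref{nf} and $D_0\tau=0$, the residual $g=K_{u,0}\tilde\tau$ is $O((1+r)^{-5/2})$. In particular $(1+r)g\in L^2$. For finitely supported $f$, \eqref{hardy2} then gives $|(g,f)|\lesssim\|K_{u,0}f\|$.

By the Riesz theorem, there is $\psi\in\ell^2$ with $(\psi,K_{u,0}f)=(g,f)$ for all such $f$. This means that $K_{u,0}\psi=-g$. So $\tilde\tau+\psi$ belongs to $\mathcal Z$, and it is nonzero because $\tilde\tau\notin\ell^2$. This is a contradiction.
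\end{proof}

\begin{proof}[Proof of Corollary \ref{reg}]
Let $\chi$ be a cut-off equal to $1$ on $B_L(z_j)$ and supported in $B_{2L}(z_j)$. Since $mL\le1$, we have $\|K_{u_j,0}(\chi f)\|\lesssim N/L$. Estimate \eqref{hardy}, applied to $\chi f$, provides $\gamma_j$ and the second bound. The case $\rho=L$ gives the first bound, because $\|Z_j\|_{B_L(z_j)}\gtrsim L^{1/2}$ for large $L$. The third follows from $\|Z_j\|_{B_\rho(z_j)}\lesssim\rho^{1/2}$.
\end{proof}

\section{Error estimate for the resolvent: Proof of Proposition \ref{res}}\label{S6}

Let $f\in\ell^2$, $g=K_{U,m}f$ and $N=\|f\|+m^{-1}\|g\|$. We use the two intermediate scales
\[
\ell=m^{-1/4}\ll\rho=m^{-3/4},\qquad\text{so that }(m\rho)^{1/2}=m^{1/8}.
\]

\paragraph{Step 1: A hybrid approximation.}
Apply Corollary \ref{reg} at each tip, with $L=\kappa/(4m)$. This gives real coefficients with $|\gamma_j|\lesssim m^{1/2}N$. Summing its last bound over dyadic annuli and using \eqref{cacc2}, we obtain
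\begin{equation}\label{grad}
\|(\nabla f,f^\perp)\|_{\{r>\rho/2\}}\lesssim(m/\rho)^{1/2}N=m^{7/8}N .
\end{equation}
For $U=\emptyset$, this follows directly from \eqref{symb}.

Let $\chi_j$ be a cut-off equal to $1$ on $B_\rho(z_j)$ and supported in $B_{2\rho}(z_j)$, and put $\chi=\sum_j\chi_j$. We smooth $f$ in the bulk, and replace it near the tips by the singular functions:
\[
F=(1-\chi)f_\ell^\parallel+\sum_j\chi_j\gamma_j\tau_j .
\]
The $\gamma_j$ are real, so $F$ lies in the domain of $D_{U,m}$. By \eqref{moll}, \eqref{grad} and Corollary \ref{reg},
\begin{equation}\label{close}
\|F-f\|\lesssim(\ell m^{7/8}+m^{1/8})N\lesssim m^{1/8}N .
\end{equation}

\paragraph{Step 2: The equation for $F$.}
We have $D_{U,m}F=(1-\chi)g_\ell^\parallel+h_1+h_2$, where
\[
h_1=(1-\chi)(D_mf^\parallel_\ell-g_\ell^\parallel),\qquad
h_2=\sum_j\Big([D_m,\chi_j](\gamma_j\tau_j-f_\ell^\parallel)+im\chi_j\gamma_j\tau_j\Big).
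\]
By \eqref{cons} and \eqref{grad}, $\|h_1\|\lesssim m^{9/8}N$. The term $h_2$ is supported in $\{r\le2\rho\}$, and
\[
\|h_2\|\lesssim\frac1\rho\sum_j\Big(\|f-\gamma_jZ_j\|_{B_{2\rho}(z_j)}+|\gamma_j|\,\|\phiC_j\|+\ell m^{7/8}N\Big)+mN\lesssim mN .
\]

\paragraph{Step 3: Duality.}
Let $H=D_{U,m}^{-1}h$ with $\|h\|=1$. Lemma \ref{cont} gives
\[
\|H\|\le m^{-1},\qquad\|H\|_{\{r<4\rho\}}\lesssim m^{-7/8},\qquad\|\nabla H\|_{\{r>\rho\}}\lesssim m^{-1/8}.
\]
Therefore $|(h_1+h_2,H)|\lesssim m^{1/8}N$. Moving the smoothing onto $H$, we also get
\[
\big|\big((1-\chi)g_\ell^\parallel-g^\parallel,H\big)\big|
\lesssim\|g\|\big(\|H\|_{\{r<4\rho\}}+\ell\|\nabla H\|_{\{r>\rho\}}\big)\lesssim m^{1/8}N .
\]
Since $D_{U,m}$ is skew-adjoint, these bounds say that $\|F-D_{U,m}^{-1}g^\parallel\|\lesssim m^{1/8}N$. With \eqref{close},
\[
\|f-D_{U,m}^{-1}g^\parallel\|\lesssim m^{1/8}\big(\|f\|+m^{-1}\|g\|\big).
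\]
For small $m$, this yields $\|f\|\lesssim m^{-1}\|K_{U,m}f\|$. The bounded skew-adjoint operator $K_{U,m}$ is therefore invertible, and the last display gives the error estimate. \qed

\section{From resolvents to spins: Arguments for Proposition \ref{var} and Lemma \ref{small}}\label{S7}

We abbreviate $G_U=K_{U,m}^{-1}$ and $G=K_m^{-1}$. Near a point $x$ with $r=r(x)\ge C$, we choose a sheet and set $W=G_U-G$. The kernel of $W$ solves the homogeneous equation in both variables there.

Let $\chi$ be a cut-off equal to $1$ on $B_{r/4}(x)$ and supported in $B_{r/2}(x)$. Then
\begin{equation}\label{geom}
G_U\chi-\chi G=G_U[\chi,K_m]G .
\end{equation}
Let $\nu(x)$ be the operator norm of the restriction of $W$ to $B_{r/8}(x)$. Applying \eqref{interior} in each variable gives, on $B_{r/16}(x)\times B_{r/16}(x)$,
\begin{equation}\label{kernel}
|W|\lesssim r^{-2}\nu(x),\qquad|\nabla W|+|W-W^{\parallel\parallel}|\lesssim r^{-3}\nu(x).
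\end{equation}
Here $W^{\parallel\parallel}$ is the block that maps $\C$ to $\C$.

\subsection{A trace formula}

\begin{lemma}\label{trace}
On any interval of masses $m>0$ on which $K_{U,m}$ is invertible,
\[
\partial_m\log\av{\sigma_U}=\sum_{x\in\Lambda}E(x),\qquad
E(x):=\tfrac12\tr\Big[\big((\partial_mK_{U,m})G_U\big)(x,x)-\big((\partial_mK_m)G\big)(x,x)\Big].
\]
\end{lemma}

\begin{proof}
The traces are unchanged by the congruence of Lemma \ref{normal}, so we may work with oriented edges. Let $m_1<m_2$ be close to each other, and let $\Omega$ be a finite set of edges. For $s\in[m_1,m_2]$, give the edges of $\Omega$ the weights of mass $s$, and all others the weights of mass $m_2$. By a Neumann series, the corresponding twisted and untwisted operators are invertible, uniformly in $s$ and $\Omega$. They have finite range, so their inverses decay exponentially, again uniformly (the Combes--Thomas estimate).

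In a finite volume $\Delta$, Theorem \ref{known}(i) and the formula for the derivative of a determinant give the asserted identity for $\partial_s$, with the sum restricted to $\Omega$. We have $\av{\sigma_U}_\Delta\ge\prod_j\av{\sigma_{u_j}}_{m_1}>0$. So by \eqref{apriori} the finite-volume inverses have uniformly bounded entries. Any limit point is a bounded right inverse of the infinite matrix. By exponential decay, it equals the $\ell^2$ inverse. We may thus integrate over $s$ and let $\Delta\uparrow\GG$.

Now let $\Omega$ exhaust $\Gamma$. Each summand converges, since the operators converge strongly and have uniformly bounded inverses. By \eqref{geom}, the summands decay exponentially in $r$, uniformly in $\Omega$, so dominated convergence applies.

On the left-hand side, the correlation at $s=m_2$ does not depend on $\Omega$. The correlation at $s=m_1$ lies between $\av{\sigma_U}_{m_1}$ and $\av{\sigma_U}_{\Delta,m_1}$, for any $\Delta$ all of whose bordering edges are in $\Omega$. It therefore tends to $\av{\sigma_U}_{m_1}$. This proves the integrated form of the identity, and the integrand is continuous in $m$.
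\end{proof}

For $r(x)\ge C$, the summand is
\begin{equation}\label{E}
E(x)=\tfrac12\sum_y\tr\big(\partial_mk_y\,W(x+y,x)\big).
\end{equation}

\subsection{The universal variation: Proof of Proposition \ref{var}}

Let $\bar W$ be the kernel of $D_{U,m}^{-1}-D_{\emptyset,m}^{-1}$, defined locally in the same way. It is smooth, takes values in the real-linear maps of $\C$, and satisfies the analogues of \eqref{geom} and \eqref{kernel}. Set
\[
\bar E(z)=\tfrac12\tr_\R\big(i\,\bar W(z,z)\big),\qquad\Phi=\int_\C\bar E .
\]
The integral converges by Step 1 below. For one tip, translation and scaling give $\Phi=c_*/m$. Put $\vartheta=1/120$, so that $c=\vartheta/2$.

\paragraph{Step 1: Small and large distances.}
We claim that
\[
\nu(x)\lesssim m^{-1}\min\big\{(mr)^{1/2},(mr)^{-1}\big\}.
\]
For $mr\le1$, Proposition \ref{res} and Corollary \ref{reg} bound the contribution of $G_U$. That of $G$ is $O(r)$ by \eqref{green}. For $mr\ge1$, \eqref{green} shows that $[\chi,K_m]G\,1_{B_{r/8}(x)}$ has Hilbert--Schmidt norm $O((mr)^{-1})$, and we use \eqref{geom}.

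By \eqref{kernel} and \eqref{E}, $|E(x)|\lesssim r^{-2}\nu(x)$. In the cells with $r\le C$, Corollary \ref{reg} and \eqref{green} give $|E(x)|\lesssim m^{-1/2}$ directly. The same bound on $\nu$ holds in the continuum for all $r>0$, with \eqref{contreg} in place of Corollary \ref{reg}. Hence the region where $mr\notin[m^\vartheta,m^{-\vartheta}]$ contributes $O(m^{-1+\vartheta/2})$ both to $\sum_xE(x)$ and to $\Phi$.

\paragraph{Step 2: Intermediate distances.}
Let $m^\vartheta\le mr(x)\le m^{-\vartheta}$. Let $P$ be a parallelogram of cells around $x$, of side comparable to $b=m^{-1+6\vartheta}\ll r$. We apply Proposition \ref{res}, for $U$ and for $\emptyset$, to constant vectors in $\C$ times $1_P$. It shows that the averages of $W^{\parallel\parallel}$ and $\bar W$ over $P\times P$ differ by $O(b^{-2}m^{-7/8})$.

By \eqref{kernel}, $W$ and $\bar W$ differ from these averages by $O(br^{-3}m^{-1})$ on $P\times P$. Moreover, $(\sum_y\partial_mk_y)^{\parallel\parallel}=i+O(m)$ by \eqref{nf}. Thus, for $z$ in the cell of $x$, \eqref{E} gives
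\[
|E(x)-\bar E(z)|\lesssim b^{-2}m^{-7/8}+br^{-3}m^{-1}+r^{-2}\lesssim m^{1+3\vartheta}.
\]
There are $O(m^{-2-2\vartheta})$ such cells, so their total error is $O(m^{-1+\vartheta})$. Lemma \ref{trace} concludes the proof. \qed

\subsection{Small masses: Proof of Lemma \ref{small}}

Discs are centred at $0$ unless a centre is given. Since $n$ is even, the cuts can be chosen well inside $B_R$. Then $K_{U,m}-K_m$ has finite rank and is supported in $B_R$.

\paragraph{Step 1: A bound uniform in the mass.}
We claim that, if $f\in\ell^2$ and $g=K_{U,m}f$ is supported in $B_{8R}$, then
\begin{equation}\label{unif}
\|f\|_{B_{20R}}\lesssim R\|g\| .
\end{equation}
Otherwise, there is a sequence with $R\to\infty$, $mR\to0$, $\|f\|_{B_{20R}}=1$ and $R\|g\|\to0$. We may assume that $z_j/R\to\zeta_j$. These limits are distinct.

Let $\chi$ be a cut-off equal to $1$ on $B_{9R}$ and supported in $B_{10R}$. Then $(1-\chi)f=-G[K_m,\chi]f$, and $\|[K_m,\chi]f\|_{\ell^1}\lesssim1$. By \eqref{green}, $|f(x)|\lesssim1/|x|$ for $|x|\ge11R$.

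Consider the rescaled spinors $Rf(R\,\cdot)$. We use \eqref{cacc}, \eqref{moll} and \eqref{cons} with $\ell=\sqrt R$. They show that a subsequence converges in $L^2_{\rm loc}$, away from the $\zeta_j$, to a holomorphic $\C$-valued spinor $F$ with $F=O(1/|z|)$ at infinity. Corollary \ref{reg}, with $L=\kappa R/4$, excludes concentration at the tips, so $\|F\|_{B_{20}}=1$. It also gives real numbers $\gamma_j$ such that
\[
\|F-\gamma_j(z-\zeta_j)^{-1/2}\|_{B_t(\zeta_j)}\lesssim t\qquad\text{for small }t.
\]

We conclude with a positivity argument of the kind used in \cite{CHI}. The function $F^2$ is meromorphic on $\C$, with at most simple poles and with residues $\gamma_j^2\ge0$. It is $O(|z|^{-2})$ at infinity, so the residues sum to zero. They therefore all vanish, and $F=0$. This contradiction proves \eqref{unif}.

If $g=0$, then $f$ vanishes on $B_{20R}$ by \eqref{unif}, so $K_mf=0$ and $f=0$. Thus $K_{U,m}$ is injective. As a finite-rank perturbation of $K_m$, it is invertible.

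\paragraph{Step 2: Summation.}
For $|x|\le6R$, estimate \eqref{unif}, Corollary \ref{reg} and \eqref{green} give $\nu(x)\lesssim(rR)^{1/2}$. Together with the direct bound near the tips, this yields $|E(x)|\lesssim R^{1/2}(1+r)^{-3/2}$. These cells contribute $O(R)$.

For $|x|>6R$, let $\chi'$ vanish on $B_{2R}$ and equal $1$ outside $B_{3R}$, and put $T=[K_m,\chi']$. We have $\chi'G_U-G\chi'=GTG_U$ and $G_U\chi'-\chi'G=-G_UTG$. Hence, near $(x,x)$,
\[
W=G\,(T\chi'-TG_UT)\,G .
\]
The operator in parentheses is supported in $B_{4R}\times B_{4R}$, and has norm $O(1/R)$ by \eqref{unif}. From \eqref{green} we get $|E(x)|\lesssim R|x|^{-2}(1+m|x|)^{-2}$. These cells contribute $O(R\log(1/(mR)))$. Lemma \ref{trace} concludes the proof. \qed

\section{Universality: Proofs of Theorems \ref{Tmag} and \ref{Tcor}}\label{S8}

\begin{proof}[Proof of Theorem \ref{Tmag}]
By Proposition \ref{var}, the derivative of $\log\av{\sigma_u}-c_*\log m$ is $O(m^{-1+c})$. This function therefore has a finite limit $\log A_u$ at $m=0$, and
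\[
\av{\sigma_u}=A_um^{c_*}(1+O(m^c)).
\]
The constant $c_*$ is the same for all graphs. On $\Z^2$, Theorem \ref{known}(iii) gives $c_*=1/8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tcor} and Corollary \ref{Ccrit}]
We use the same tips $z_j/\delta$ for both graphs. All bounds below are uniform for $z$ in a compact set of configurations of distinct points.

\paragraph{Step 1: The case $\bar m>0$.}
Put $\mathcal R_\GG(m)=\av{\sigma_U}/\prod_j\av{\sigma_{u_j}}$, with all correlations taken at mass $m$. For $m\ge\delta\bar m$, the tips are $\kappa/m$-separated, with $\kappa$ independent of $\delta$. The terms $\Phi$ in Proposition \ref{var} cancel between the two graphs. So, for every small fixed $m_1$,
\[
\Big|\log\frac{\mathcal R_\GG(\delta\bar m)}{\mathcal R_{\Z^2}(\delta\bar m)}\Big|
\le\Big|\log\frac{\mathcal R_\GG(m_1)}{\mathcal R_{\Z^2}(m_1)}\Big|+Cm_1^c .
\]
Take large, pairwise non-adjacent neighbourhoods $\Delta_j$ of the $u_j$. The Griffiths inequalities give
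\[
\prod_j\av{\sigma_{u_j}}\le\av{\sigma_U}\le\prod_j\av{\sigma_{u_j}}_{\Delta_j}.
\]
Hence $\mathcal R(m_1)\to1$ on both graphs as $\delta\to0$. Let $\delta\to0$ and then $m_1\to0$. Together with Theorem \ref{Tmag}, this proves the claim.

\paragraph{Step 2: The case $\bar m=0$.}
The function $\beta\mapsto\av{\sigma_U}_\beta$ is right-continuous, being an infimum of continuous increasing functions. We may therefore integrate Lemma \ref{small} from $m=0$, with $R$ comparable to $1/\delta$. On both graphs, for small $\epsilon$ and $\delta$, we get
\[
|\log S^\delta(\epsilon;z)-\log S^\delta(0;z)|\lesssim\epsilon\log(1/\epsilon).
\]
Apply Step 1 with $\bar m=\epsilon$, and then let $\epsilon\to0$. This proves Theorem \ref{Tcor}.

Finally, Theorem \ref{known}(iii) gives Corollary \ref{Ccrit} with $\mathcal C=C_\square/A_\square$, where $A_\square$ is the amplitude in Theorem \ref{Tmag} for $\Z^2$.
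\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AM} H. Au-Yang and B. M. McCoy, Theory of layered Ising models II, \emph{Phys. Rev. B} 10 (1974).
\bibitem{Baxter} R. J. Baxter, Solvable eight-vertex model on an arbitrary planar lattice, \emph{Philos. Trans. Roy. Soc. London A} 289 (1978).
\bibitem{BGJS} G. Benettin, G. Gallavotti, G. Jona-Lasinio and A. L. Stella, On the Onsager--Yang value of the spontaneous magnetization, \emph{Comm. Math. Phys.} 30 (1973).
\bibitem{Che} D. Chelkak, Ising model and s-embeddings of planar graphs, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 57 (2024).
\bibitem{CCK} D. Chelkak, D. Cimasoni and A. Kassel, Revisiting the combinatorics of the 2D Ising model, \emph{Ann. Inst. Henri Poincar\'e D} 4 (2017).
\bibitem{CHI} D. Chelkak, C. Hongler and K. Izyurov, Conformal invariance of spin correlations in the planar Ising model, \emph{Ann. of Math.} 181 (2015).
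\bibitem{CHM} D. Chelkak, C. Hongler and R. Mahfouf, Magnetization in the zig-zag layered Ising model and orthogonal polynomials, \emph{Ann. Inst. Fourier} 74 (2024).
\bibitem{CIM} D. Chelkak, K. Izyurov and R. Mahfouf, Universality of spin correlations in the Ising model on isoradial graphs, \emph{Ann. Probab.} 51 (2023).
\bibitem{CDC} D. Cimasoni and H. Duminil-Copin, The critical temperature for the Ising model on planar doubly periodic graphs, \emph{Electron. J. Probab.} 18 (2013).
\bibitem{DSC} G. Delfino, P. Simonetti and J. L. Cardy, Asymptotic factorisation of form factors in two-dimensional quantum field theory, \emph{Phys. Lett. B} 387 (1996).
\bibitem{Dub1} J. Dub\'edat, Exact bosonization of the Ising model, arXiv:1112.4399.
\bibitem{Dub2} J. Dub\'edat, Dimers and families of Cauchy--Riemann operators I, \emph{J. Amer. Math. Soc.} 28 (2015).
\bibitem{JRS} M. Josien, C. Raithel and M. Sch\"affner, Stochastic homogenization and geometric singularities: a study on corners, arXiv:2201.09938.
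\bibitem{KC} L. P. Kadanoff and H. Ceva, Determination of an operator algebra for the two-dimensional Ising model, \emph{Phys. Rev. B} 3 (1971).
\bibitem{KOS} R. Kenyon, A. Okounkov and S. Sheffield, Dimers and amoebae, \emph{Ann. of Math.} 163 (2006).
\bibitem{Kon} V. A. Kondrat'ev, Boundary value problems for elliptic equations in domains with conical or angular points, \emph{Trudy Moskov. Mat. Obshch.} 16 (1967).
\bibitem{Li} Z. Li, Critical temperature of periodic Ising models, \emph{Comm. Math. Phys.} 315 (2012).
\bibitem{MR} G. Mikhalkin and H. Rullg\aa rd, Amoebas of maximal area, \emph{Int. Math. Res. Not.} (2001).
\bibitem{Palmer} J. Palmer, \emph{Planar Ising Correlations}, Birkh\"auser, 2007.
\bibitem{Tam} H. Tamura, Resolvent convergence in norm for Dirac operator with Aharonov--Bohm field, \emph{J. Math. Phys.} 44 (2003).
\bibitem{Wu} T. T. Wu, Theory of Toeplitz determinants and the spin correlations of the two-dimensional Ising model I, \emph{Phys. Rev.} 149 (1966).
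\bibitem{WMTB} T. T. Wu, B. M. McCoy, C. A. Tracy and E. Barouch, Spin-spin correlation functions for the two-dimensional Ising model: exact theory in the scaling region, \emph{Phys. Rev. B} 13 (1976).
\bibitem{Yang} C. N. Yang, The spontaneous magnetization of a two-dimensional Ising model, \emph{Phys. Rev.} 85 (1952).
\bibitem{ZP} V. V. Zhikov and S. E. Pastukhova, On operator estimates for some problems in homogenization theory, \emph{Russ. J. Math. Phys.} 12 (2005).
\end{thebibliography}

\end{document}
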